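\documentclass[a4paper,11pt,reqno]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pms}{P_{\mathrm{ms}}}
\DeclareMathOperator{\sym}{sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Order, stages and memory of general linear methods}
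\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constant factors, the highest order of an explicit
zero-stable general linear method with $s$ stages whose $r$ stored values
approximate linear combinations of scaled derivatives of the solution. It is
$r+\min\{s,\ r^{3/4}s^{1/2}+r^{1/3}s^{2/3}\}$. For methods which store only
past values of the solution and of its first derivative it is
$r+(rs)^{1/2}+s^{2/3}$.
\end{abstract}

\section{Introduction}

The two classical families of integrators for ordinary differential equations
each have an order barrier. Dahlquist~\cite{Dahlquist} proved that a
zero-stable linear multistep formula with $r$ steps has order at most $r+2$,
and at most $r$ if it is explicit. Butcher~\cite{B65,B85} proved that an
explicit Runge--Kutta method of order $p\ge5$ needs more than $p$ stages, that
$p+3$ are needed when $p\ge8$, and that the excess over $p$ is
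unbounded~\cite{B75}. The known Runge--Kutta methods of arbitrary order use
quadratically many stages (Gragg~\cite{Gragg}, Cooper--Verner~\cite{CV} and
recently He--Huang~\cite{HH}).

General linear methods~\cite{B66} contain both families. Such a method passes
$r$ vectors from one step to the next and evaluates the vector field $s$ times
in each step. Accounts of the theory can be found in the survey~\cite{B06} and
in the books of Jackiewicz~\cite{Jackiewicz} and
Hairer--N\o rsett--Wanner~\cite{HNW}. The hybrid formulas of
Gragg--Stetter~\cite{GS} showed early on that the two resources can be
combined with profit. This raises the question of the barrier which replaces
those of Dahlquist and Butcher: what order can be reached with $r$ values and
$s$ stages?

For fully implicit methods Burrage~\cite{Burrage} obtained the order $2s+r-1$
in a family of multistep Runge--Kutta methods. For explicit methods the only
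general upper bounds that we know come from the scalar linear test equation,
see Jeltsch--Nevanlinna~\cite{JN}, and they have the size of the product $rs$.
As far as we know, it has also not been decided whether the freedom to store
arbitrary combinations of derivatives gives an asymptotic advantage over the
storage of past values.

Here we answer both questions up to absolute constants. We work with methods
whose stored values approximate linear combinations of the scaled derivatives
of the solution, as in~\cite{B93,Jackiewicz}, and we assume nothing about the
stage order. The highest order of an explicit zero-stable method has four
regimes:
$$
\begin{array}{c|c|c|c|c}
\text{stages} & s\le r & r\le s\le r^{3/2} & r^{3/2}\le s\le r^{5/2} & s\ge r^{5/2}\\
\hline
\text{order} & r & s & r^{3/4}s^{1/2} & r^{1/3}s^{2/3}
\end{array}
$$
For multistep Runge--Kutta methods the answer is $r+(rs)^{1/2}+s^{2/3}$. The
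two laws agree for bounded $r$ and for bounded $s/r$. When both quantities are
large the general methods are better by an unbounded factor. For instance, to
reach order $p$ with $O(p)$ stages a memory of size $p^{2/3}$ is necessary and
sufficient, while a multistep Runge--Kutta method needs a memory of size $p$.
The upper bounds do not use stability and hold also for diagonally implicit
methods. They do not cover nonlinear starting procedures, see
Remark~\ref{rem:limits}.

For the upper bounds we compare the stages with the iterated integrals indexed
by rooted trees. The combinations of stages which agree with these integrals
generate a space of exponential sums which is almost invariant under
differentiation. Triangularity bounds its dimension, and the memory bounds the
growth of the sum of its translates. The methods which attain the bounds are
multiderivative Adams formulas. Their derivatives are computed from values of
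the vector field, in one case gradually over many steps, with the intermediate
results kept in compressed form.

Several ingredients have earlier sources. Linear algebra on the stage errors
goes back to Albrecht~\cite{Albrecht}, and invariant subspaces were used to
prove barriers by Biswas--Ketcheson--Seibold--Shirokoff~\cite{BKSS}. Taylor
coefficients are replaced by finite differences in~\cite{BBMRZ}, corrections
are spread over consecutive steps in~\cite{CMO}, and the doubling of the
precision by Newton's method is that of Brent--Kung~\cite{BK}.

\bigskip
The paper is arranged as follows. Sect.~\ref{sec:glm} contains the
definitions. In Sect.~\ref{sec:trees} we turn the order conditions into
relations between exponential sums, and in Sect.~\ref{sec:exp} we iterate
these relations over several steps. The barriers are proved in
Sect.~\ref{sec:barriers}. In Sect.~\ref{sec:hermite} we show how to compute
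derivatives of the solution with few evaluations, and in
Sect.~\ref{sec:methods} we build methods out of these computations.
Sect.~\ref{sec:main} puts the two halves together. An elementary spanning
lemma is proved in App.~\ref{app:span}.

\section{General linear methods}
\label{sec:glm}

Let $f:\RR^d\to\RR^d$ be smooth, with $d$ arbitrary. We measure time in units
of the step size $h$, starting from the beginning of the current step, so that
the exact solution satisfies
$$
\dot y=hf(y),\qquad y(0)=\eta,\qquad y(t)=\sum_{j\ge0}y_j\,h^jt^j .
$$
Functions of $h$ are identified with their Taylor series at $h=0$. A linear
functional $\ell$ on $\RR[t]$ acts on $y$ term by term, and
$\ell(y)=\sum_j\ell(t^j)h^jy_j$ is an arbitrary linear combination of scaled
derivatives. We write $a\lesssim b$ if $a/b$ is bounded by an absolute
constant, and $a\asymp b$ if $a\lesssim b\lesssim a$.

A \emph{general linear method} with $r\ge1$ values and $s\ge1$ stages is given
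by real matrices $A,U,B,V$. It maps $\xi_1,\dots,\xi_r\in\RR^d$ to
$\xi_1^+,\dots,\xi_r^+$ by
\begin{equation}
\label{eq:glm}
Y_i=\sum_{b=1}^rU_{ib}\,\xi_b+\sum_{j=1}^sA_{ij}\,hf(Y_j),\qquad
\xi^+_a=\sum_{b=1}^rV_{ab}\,\xi_b+\sum_{j=1}^sB_{aj}\,hf(Y_j).
\end{equation}
The method is \emph{explicit} if $A$ is strictly lower triangular,
\emph{triangular} if $A$ is lower triangular, and \emph{zero-stable} if the
powers of $V$ are bounded. The number $r$ counts the vectors passed between
steps. The work space used inside a step is not counted.

\begin{definition}
\label{def:order}
The method has \emph{order} $p$ if there is a column
$\ell=(\ell_1,\dots,\ell_r)^T$ of linear functionals on $\RR[t]$ such that
$U\ell(1)=(1,\dots,1)^T$ and, for all $f$ and $\eta$, the input $\xi=\ell(y)$
produces the output
$$
\xi^+=\ell\big(y(\cdot+1)\big)+O(h^{p+1}).
$$
We speak of a \emph{multistep Runge--Kutta method} if $\ell_1(g)=g(0)$ and
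every $\ell_a$ has the form $g\mapsto g(-j)$ or $g\mapsto\dot g(-j)$ with an
integer $j\ge0$.
\end{definition}

We denote by $P(r,s)$ the highest order of an explicit zero-stable method with
at most $r$ values and at most $s$ stages, and by $\Pms(r,s)$ the same
quantity for multistep Runge--Kutta methods.

\begin{example}
\label{ex:adams}
A Runge--Kutta method has the single value $y(0)$. The Adams--Bashforth
formula of order $r$ has one stage and the $r$ values
$y(0),\dot y(-1),\dots,\dot y(1-r)$. Hence $P(r,s)\ge\Pms(r,s)\ge r$.
\end{example}

\section{Trees and exact weights}
\label{sec:trees}

Let $\cA$ be the commutative polynomial algebra over $\CC$ generated by the
rooted trees. Its monomials are the forests, and we write $\cA_k$ for the span
of the forests with \emph{fewer than} $k$ vertices. The tree obtained by
joining a forest $\sigma$ to a new root is $[\sigma]$, and $\bullet=[1]$. As
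in~\cite[Sect.~4]{Gubinelli}, we collect the iterated integrals indexed by
forests into an algebra homomorphism which turns grafting into integration:
$$
X:\cA\to\CC[t],\qquad X^{[\sigma]}(t)=\int_0^tX^\sigma(u)\,du .
$$
In particular $X^\bullet=t$, and $X^\sigma$ has degree less than $k$ for
$\sigma\in\cA_k$.

We need three standard facts about B-series~\cite{B72,HW,HNW}. Let $F(\tau)$
be the elementary differential of the tree $\tau$ at $\eta$, let $|\tau|$ be
its number of vertices and $\sym(\tau)$ its symmetry factor. First, if
$a$ is a multiplicative function on forests then
\begin{equation}
\label{eq:bseries}
Y=\eta+\sum_\tau\frac{h^{|\tau|}}{\sym(\tau)}\,a(\tau)F(\tau)
\quad\Longrightarrow\quad
hf(Y)=\sum_{\tau=[\sigma]}\frac{h^{|\tau|}}{\sym(\tau)}\,a(\sigma)F(\tau).
\end{equation}
Second, $y(t)$ is the series with coefficients $a(\tau)=X^\tau(t)$. Third, two
such series agree up to $O(h^{p+1})$ for all $d,f,\eta$ only if their
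coefficients agree for $|\tau|\le p$.

Fix a method of order $p$. By~\eqref{eq:bseries} the coefficients of its
stages form the homomorphism $\Phi:\cA\to\CC^s$, for the componentwise
product, determined by
\begin{equation}
\label{eq:phi}
\Phi^{[\sigma]}=U\ell(X^{[\sigma]})+A\Phi^\sigma .
\end{equation}
The order conditions are $V\ell(1)=\ell(1)$ and
\begin{equation}
\label{eq:order}
\ell\big(X^{[\sigma]}(\cdot+1)\big)=V\ell(X^{[\sigma]})+B\Phi^\sigma,
\qquad\sigma\in\cA_p .
\end{equation}
Let $c=\Phi^\bullet$ be the vector of abscissae and $C$ the diagonal matrix
with entries $c_i$. For a polynomial $g$ we write $g(c)$ for the column with
entries $g(c_i)$.

\begin{definition}
The space $W_k$ of \emph{exact weights} of level $k\ge1$ consists of the row
vectors $w\in\CC^s$ such that $w\Phi^\sigma=wX^\sigma(c)$ for all
$\sigma\in\cA_k$.
\end{definition}

\begin{example}
For the explicit midpoint rule $c=(0,\frac12)^T$ and $\Phi^{[\bullet]}=0$,
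whereas $X^{[\bullet]}(c)=(0,\frac18)^T$. Thus $W_2=\CC^2$, and $W_k$ is
spanned by $(1,0)$ for $k\ge3$. The weight $B=(0,1)$ lies in $W_2$ but not in
$W_3$.
\end{example}

To a row vector $w$ and to the functionals $\ell_a$ we associate the formal
series
$$
\hat w(z)=\sum_{i=1}^sw_ie^{c_iz},\qquad
\hat\ell_a(z)=\sum_{j\ge0}\ell_a(t^j)\frac{z^j}{j!},
$$
and $\hat B$ is the column of the series associated to the rows of $B$. We let
$\Lambda\subset\CC[[z]]$ be the span of the $\hat\ell_a$. It has dimension at
most $r$, and it contains a series with nonzero constant term because
$\ell(1)\ne0$. With $\partial=d/dz$ we have $\partial\hat w=\widehat{wC}$.

\begin{lemma}
\label{lemma:weights}
If $w\in W_{k+1}$ then $w$, $wC$ and $wA$ belong to $W_k$, and
\begin{equation}
\label{eq:stage}
\hat w=wU\hat\ell+z\,\widehat{wA}+O(z^{k+1}).
\end{equation}
The rows of $B$ belong to $W_p$, and
\begin{equation}
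\label{eq:step}
e^z\hat\ell=V\hat\ell+z\hat B+O(z^{p+1}).
\end{equation}
\end{lemma}

\begin{proof}
For a polynomial $g$ we have $X^{g(\bullet)}=g$ and
$\Phi^{g(\bullet)}=g(c)$. So a row $v$ lies in $W_k$ as soon as
$v\Phi^\sigma$ depends only on $X^\sigma$ for $\sigma\in\cA_k$. This holds for
$v=w$, for $v=wC$ because $wC\Phi^\sigma=w\Phi^{\bullet\sigma}$, and for
$v=wA$ because~\eqref{eq:phi} gives
$$
wA\Phi^\sigma=wX^{[\sigma]}(c)-wU\ell(X^{[\sigma]}),\qquad\sigma\in\cA_k .
$$
Taking $\sigma=\bullet^j$ we get $wg(c)=wU\ell(g)+wA\dot g(c)$ for
$g=t,\dots,t^k$. The same is true for $g=1$ by the condition on $U\ell(1)$.
This is eq.~\eqref{eq:stage}, coefficient by coefficient. The statements about
$B$ follow in the same way from~\eqref{eq:order} and $V\ell(1)=\ell(1)$.
\end{proof}

\section{Exponential polynomials}
\label{sec:exp}

By an \emph{invariant space} we mean a finite dimensional subspace
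$\cE\subset\CC[[z]]$ with $\partial\cE\subset\cE$. It has a basis
$\{z^je^{xz}:x\in\CC,\ 0\le j<\mu(x)\}$. We call $\mu(x)$ the multiplicity of
$x$, we call $x$ a node if $\mu(x)>0$, and we write $\#\cE$ for the number of
nodes. The sum and the intersection of invariant spaces correspond to the
maximum and the minimum of the multiplicities. The space $\cE^+=\cE+z\cE$ is
invariant, each node having its multiplicity raised by one, so that
$$
\dim\cE^+=\dim\cE+\#\cE\le2\dim\cE .
$$

Let $Z_K=\CC[[z]]/z^K\CC[[z]]$. The elements of $\cE$ solve a linear
differential equation with constant coefficients of order $\dim\cE$. Therefore
\begin{equation}
\label{eq:inj}
\text{the map $\cE\to Z_K$ is injective if $\dim\cE\le K$.}
\end{equation}
A relation between subspaces of $\CC[[z]]$ is said to hold in $Z_K$ if it
holds for their images. We call an invariant space $\cE$ \emph{closed at order
$K$} if
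$$
\cE\subset\Lambda+z\cE\quad\text{and}\quad e^z\Lambda\subset\Lambda+z\cE
\qquad\text{in }Z_K .
$$
The effect of $n$ consecutive steps is described by the invariant space
$\cE_n=\sum_{0\le j<n}e^{jz}\cE$, with $\cE_0=0$. Note that $\#\cE_n\ge n$ if
$\cE\ne0$.

\begin{lemma}
\label{lemma:unroll}
Let $\cE$ be closed at order $K$. Then
\begin{equation}
\label{eq:unroll}
e^{nz}\Lambda\subset\Lambda+z\cE_n\quad\text{in }Z_K,\qquad n\ge0 .
\end{equation}
If $\dim\cE_n^+\le K$ then $\#\cE_n\le r$. If $\cE=0$ then $K\le r$.
\end{lemma}

\begin{proof}
We compute in $Z_K$. The inclusion
$e^{(n+1)z}\Lambda\subset e^{nz}\Lambda+ze^{nz}\cE$ gives~\eqref{eq:unroll} by
induction. Then
$e^{jz}\cE\subset e^{jz}\Lambda+ze^{jz}\cE\subset\Lambda+z\cE_{j+1}$, so that
$\cE_n^+\subset\Lambda+z\cE_n$. If $\dim\cE_n^+\le K$ it follows
from~\eqref{eq:inj} that $\dim\cE_n^+\le r+\dim\cE_n$. If $\cE=0$, the image
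of $\Lambda$ is stable under multiplication by $e^z-1$, which generates the
algebra $Z_K$. It is thus an ideal containing a unit, and $r\ge\dim Z_K=K$.
\end{proof}

A first consequence is a rough bound which does not require triangularity.

\begin{proposition}
\label{prop:linear}
Every method of order $p$ satisfies $p\le2r+3s$.
\end{proposition}

\begin{proof}
We may assume $p\ge s+2$. One of the $s+1$ inclusions
$W_p\subset\dots\subset W_{p-s-1}$ is an equality, say $W_K=W_{K-1}$ with
$p-s\le K\le p$. By Lemma~\ref{lemma:weights}, the space
$\cE=\hat W_K=\{\hat w:w\in W_K\}$ is invariant and closed at order $K$. It
has at most $s$ nodes, all of multiplicity one. If $\cE=0$ then $K\le r$.
Otherwise let $n$ be the first integer with $\#\cE_n>r$. Then
$\#\cE_n\le r+s$, and Lemma~\ref{lemma:unroll} gives
$K<\dim\cE_n^+=2\#\cE_n\le2(r+s)$.
\end{proof}

\section{Order barriers}
\label{sec:barriers}

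When $s$ is large the chain $W_k$ need not have two equal terms, and we must
work with spaces which are only almost invariant. For a space $W$ of row
vectors let
$$
W^i=\{w\in W:\ w_j=0\text{ for all }j>i\},\qquad0\le i\le s .
$$
The next lemma is the main tool. It rests on the fact that $C$ is diagonal,
which expresses that the method evaluates $f$ and none of its derivatives.

\begin{lemma}
\label{lemma:flag}
Let $\delta\ge1$ and $\phi\ge1$. Let $W\subset W'$ be spaces of row vectors
with $WC\subset W'$ and $\dim W'/W\le\delta$, and let $\cN\subset\CC[[z]]$ be
a subspace with $\dim(\cN+\partial\cN)/\cN\le1$. Denote by $E_i$ and $G_i$ the
images of $\hat W^i$ and of $\hat W^i+z\hat W^i$ in $\CC[[z]]/\cN$. If
$$
\dim G_i\le\dim E_i+\phi\qquad\text{for }0\le i\le s,
$$
then $\dim E_s\le11\,\delta\phi$.
\end{lemma}

\begin{proof}
On pairs of row vectors define
$$
\pi(u,v)=\hat u+z\hat v,\qquad T(u,v)=(uC+v,\,vC),\qquad D(u,v)=(v,0).
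$$
Then $\pi T=\partial\pi$. The map $T-D$ is diagonal and commutes with $D$, and
$D^2=0$. So $D$ is the nilpotent part of $T$, and in particular a polynomial
in $T$. The space $M_i$ of pairs supported in $\{1,\dots,i\}$ is stable under
$T$.

Let $Q=\{x\in W\oplus W:\pi x\in\cN\}$, $Q_i=Q\cap M_i$ and
$Q^\circ=\{x\in Q:Tx\in Q\}$. For $x\in Q$ we have $Tx\in W'\oplus W'$ and
$\pi Tx\in\partial\cN$. Hence $\dim Q/Q^\circ\le2\delta+1$, and
$\{0,\dots,s\}$ splits into at most $2\delta+2$ intervals on each of which the
image of $Q_i$ in $Q/Q^\circ$ is constant.

Take $i<j$ in one of these intervals, and let $S$ be the image of $Q_j$ in
$M_j/M_i$. After subtracting an element of $Q_i$, any $x\in Q_j$ lies in
$Q^\circ$, and then $Tx\in Q_j$. Thus $S$ is stable under $T$, and therefore
under $D$. Since $D^2=0$,
\begin{equation}
\label{eq:socle}
\dim S\le2\dim\ker(D|_S).
\end{equation}
Put $n=\dim W^j/W^i$. From $\dim Q_i=2\dim W^i-\dim G_i$, and the same for
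$j$, we get
$$
\dim S=2n-\dim G_j+\dim G_i .
$$
An element of $\ker(D|_S)$ is the class of a pair $(u,v)\in Q_j$ with
$v\in W^i$. It is determined by $u$ modulo $W^i$, and the image of $\hat u$
lies in $G_i$. So $\ker(D|_S)$ embeds into the kernel of the surjection
$W^j/W^i\to(E_j+G_i)/G_i$, and
$$
\dim\ker(D|_S)\le n-\dim E_j+\dim G_i .
$$
Now~\eqref{eq:socle} gives $2\dim E_j\le\dim G_i+\dim G_j$, whence
$\dim E_j-\dim E_i\le2\phi$.

From the end of one interval to the beginning of the next, $\dim E_i$ grows by
at most one. As $E_0=0$, we conclude that
$\dim E_s\le2\phi(2\delta+2)+2\delta+1\le11\delta\phi$.
\end{proof}

In the rest of this section we fix a triangular method of order $p\ge2$ and we
set
\begin{equation}
\label{eq:params}
K=\lceil p/2\rceil,\qquad\delta=\lceil6s/p\rceil,\qquad m=11\,\delta(r+\delta).
\end{equation}
Triangularity is used only in the following way. If $w\in W^i_{k+1}$ then
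$wA\in W_k^i$, so eq.~\eqref{eq:stage} gives
\begin{equation}
\label{eq:triangular}
\hat W^i_{k+1}\subset\Lambda+z\hat W^i_k\quad\text{in }Z_K,
\qquad k\ge K,\quad0\le i\le s .
\end{equation}

\subsection{A single step}

\begin{proposition}
\label{prop:single}
Either $p\le6(m+1)$, or there are a level $k$ with $K\le k<p$ and an invariant
space $\cE$ with the following properties:
\begin{enumerate}
\item $\dim W_k/W_{k+1}\le\delta$ and $\dim\cE\le m$;
\item $\cE=\hat W_k=\hat W_{k+1}$ in $Z_K$;
\item $\cE$ is closed at order $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a level $k\in\{K,\dots,p-1\}$ thin if $\dim W_k/W_{k+1}\le\delta$. There
are at least $p/3$ levels, and fewer than $s/\delta\le p/6$ of them fail to be
thin. So more than $p/6$ levels are thin.

For a thin level we apply Lemma~\ref{lemma:flag} with $W=W_{k+1}$, $W'=W_k$
and $\cN=z^K\CC[[z]]$. By~\eqref{eq:triangular}, $G_i$ is contained in the
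image of $\Lambda+z\hat W_k^i$. Since $\dim W_k^i/W_{k+1}^i\le\delta$, this
image has dimension at most $r+\delta+\dim E_i$. We can take $\phi=r+\delta$,
and we find that the image of $\hat W_{k+1}$ in $Z_K$ has dimension at most
$m$.

Suppose that $\hat W_k\ne\hat W_{k+1}$ in $Z_K$ for every thin $k$. For the
smallest thin $k$ the image of $\hat W_{k+1}$ then has dimension at least
$p/6-1$, which gives the first alternative.

Otherwise fix a thin $k$ with $\hat W_k=\hat W_{k+1}$ in $Z_K$. Let $u$ be a
column of elements of $\hat W_{k+1}$ whose images form a basis of this common
image. The entries of $\partial u$ lie in $\hat W_k$, so
$\partial u=Mu+O(z^K)$ for a constant matrix $M$, and
$u=e^{Mz}u(0)+O(z^K)$. The span $\cE$ of the entries of $e^{Mz}u(0)$ is
invariant and has the first two properties. The third follows from
Lemma~\ref{lemma:weights}, since the rows of $B$ lie in $W_p\subset W_{k+1}$.
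\end{proof}

For methods which store past values this is already enough.

\begin{theorem}
\label{th:barrier-ms}
A triangular multistep Runge--Kutta method of order $p\ge2$ satisfies
$p\lesssim\delta(r+\delta)$, where $\delta=\lceil6s/p\rceil$.
\end{theorem}

\begin{proof}
We may assume the second alternative of Prop.~\ref{prop:single}. By the first
row of~\eqref{eq:step} there is $u\in\cE$ such that
$$
e^z-\sum_bV_{1b}\,\hat\ell_b-zu=O(z^K).
$$
Each $\hat\ell_b$ is $e^{-jz}$ or $ze^{-jz}$ with $j\ge0$. So the left hand
side contains the basis function $e^z$ with coefficient one, and it is not
zero. It lies in an invariant space of dimension at most $1+2r+2m$.
By~\eqref{eq:inj} we get $K\le2r+2m$.
\end{proof}

\subsection{Several steps}

For a general method the space $\cE$ can be much smaller than $p$, the order
being accumulated over many steps. We then apply Lemma~\ref{lemma:flag} to
each of these steps, modulo the contribution of the earlier ones.

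\begin{theorem}
\label{th:barrier}
A triangular method of order $p\ge2$ satisfies
$$
p\lesssim r\delta^2+r^{3/2}\delta,\qquad\delta=\lceil6s/p\rceil .
$$
\end{theorem}

\begin{proof}
Since $m\lesssim r\delta^2$, we may assume the second alternative of
Prop.~\ref{prop:single}. By Lemma~\ref{lemma:unroll} we may also assume
$\cE\ne0$. Let $N\ge0$ be the largest integer with $\dim\cE_N^+\le K$. Then
\begin{equation}
\label{eq:N}
N\le\#\cE_N\le r,\qquad K<\dim\cE_{N+1}^+\le2\dim\cE_N+2m,
\end{equation}
and it remains to bound $\dim\cE_N$. From now on we compute in $Z_K$.
By~\eqref{eq:inj}, we can identify $\cE_N^+$ and its subspaces with their
images.

Put $\mu_0=\lceil\sqrt{\delta m}\rceil$ and $\nu=m/\mu_0$. Let $\cL$ be the
invariant space obtained from $\cE_N$ by lowering to $\mu_0$ all the
multiplicities which exceed $\mu_0$. Then $\dim\cL\le\mu_0r$. For
$0\le n\le N$ define
$$
\cB_n=\cL+\cE_n,\qquad\Lambda_n=\Lambda\cap\cB_n^+,
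$$
so that $\cB_0=\cL$ and $\cB_N=\cE_N$. The numbers
$\kappa_n=\dim\Lambda_{n+1}/\Lambda_n$ satisfy $\sum_{n<N}\kappa_n\le r$.

Fix $n<N$. We have $\cB_{n+1}=\cB_n+e^{nz}\cE$. Because $\cB_n$ contains
$\cL$, the multiplicities of $\cB_{n+1}$ and $\cB_n$ can differ only at nodes
where $e^{nz}\cE$ has multiplicity greater than $\mu_0$. There are at most
$\nu$ such nodes, and therefore
\begin{equation}
\label{eq:upgrade}
\dim(\cB_{n+1}\cap\cB_n^+)/\cB_n\le\nu .
\end{equation}
Consider the following subspaces of $\cB_{n+1}$:
$$
H_i=\cB_n+e^{nz}\hat W^i_{k+1},\qquad H_i'=\cB_n+e^{nz}\hat W^i_k .
$$
With $d_i=\dim H_i/\cB_n$ we have $\dim H_i'/\cB_n\le d_i+\delta$, and
$H_s=\cB_{n+1}$.

We use Lemma~\ref{lemma:flag} with $W=W_{k+1}$, $W'=W_k$ and
$\cN=e^{-nz}\cB_n^++z^K\CC[[z]]$. The hypothesis on $\cN$ holds because
$e^{-nz}\cB_n^+$ is invariant. Multiplication by $e^{nz}$ identifies $E_i$
with $(H_i+\cB_n^+)/\cB_n^+$ and $G_i$ with $(H_i+zH_i)/\cB_n^+$.
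By~\eqref{eq:upgrade},
$$
\dim E_i\ge d_i-\nu .
$$
On the other hand, \eqref{eq:triangular} and~\eqref{eq:unroll} give
$$
e^{nz}\hat W^i_{k+1}\subset e^{nz}\Lambda+ze^{nz}\hat W_k^i
\subset\Lambda+zH_i' .
$$
If an element $x$ of the left hand side is written as $x=\lambda+zx'$ with
$\lambda\in\Lambda$ and $x'\in H_i'$, then $\lambda=x-zx'$ lies in
$\cB_{n+1}^+$, hence in $\Lambda_{n+1}$. It follows that
$H_i+zH_i\subset\cB_n^++\Lambda_{n+1}+zH_i'$. Both $\Lambda_n$ and $z\cB_n$
are contained in $\cB_n^+$, so
$$
\dim G_i\le\kappa_n+d_i+\delta .
$$
The lemma thus applies with $\phi=\kappa_n+\delta+\nu$, and it yields
$$
\dim\cB_{n+1}/\cB_n=d_s\le\nu+11\,\delta(\kappa_n+\delta+\nu).
$$
We sum over $n<N$, using $N\le r$, $\sum_n\kappa_n\le r$ and
$\delta\nu\le\sqrt{\delta m}$:
$$
\dim\cE_N\le\mu_0r+12\,\delta r(1+\delta+\nu)
\lesssim r\big(\delta^2+\sqrt{\delta m}\big).
$$
Finally $\sqrt{\delta m}\lesssim\delta\sqrt r+\delta^2$ by~\eqref{eq:params},
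and the theorem follows from~\eqref{eq:N}.
\end{proof}

\section{Computation of Hermite data}
\label{sec:hermite}

We turn to the constructions. An explicit method is a program which forms
linear combinations, with real coefficients independent of $f,\eta,h$, of the
inputs and of the vectors $hf(Y)$ already evaluated. We call these
combinations \emph{available}, and a polynomial in $t$ is available if its
coefficients are. In the programs below $f$ is evaluated only at points
$\eta+O(h)$, which is the condition on $U\ell(1)$ in
Def.~\ref{def:order}.

A series $g=\sum_jh^jg_j(t)$ is \emph{graded} if every $g_j$ is a polynomial
of degree at most $j$. The solution $y$ is graded. So are smooth functions of
graded series and their remainders modulo a polynomial. We will use two simple
observations.
\begin{enumerate}
\item If $g$ is graded and $v=g+O(h^k)$ is an available polynomial, we can
make $v$ graded, without changing this relation, by dropping its terms of
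degree $\ge k$ in $t$.
\item If $v=\eta+O(h)$ is available and graded, then $k$ evaluations give
$hf(v)$ up to $O(h^{k+1})$, as a combination of these evaluations alone.
Indeed $f(v)$ is a polynomial of degree less than $k$ up to $O(h^k)$, and we
can interpolate it at $k$ points.
\end{enumerate}

Let $\omega=\prod_a(t-x_a)^{\mu_a}$ with distinct real $x_a$ and $\mu_a\ge1$.
We identify $\cM=\RR[t]/(\omega)$ with the polynomials of degree less than
$\deg\omega$, and we denote by $u$ the remainder of $y$ modulo $\omega$. It
carries the same information as the derivatives $y^{(j)}(x_a)$,
$0\le j<\mu_a$.

\begin{lemma}[Picard sweep]
\label{lemma:sweep}
If $u$ is available up to $O(h^{p+1})$, then $p$ evaluations give
$y^{(j)}(x_a)$ for all $a$ and $1\le j\le\mu_a$, up to $O(h^{p+1})$, as
combinations of these evaluations alone.
\end{lemma}

\begin{proof}
We have $\dot y=hf(y)\equiv hf(u)$ modulo $\omega$, and $hf(u)$ is obtained
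from the two observations above.
\end{proof}

One sweep thus raises all the multiplicities by one. To go faster we first
study a linear problem.

\subsection{Linear equations}

Fix a linear map $\cI:\cM\to\cM$. For a graded series $J(t)$ of $d\times d$
matrices and $\rho\in\cM\otimes\RR^d$, the equation
\begin{equation}
\label{eq:linear}
\eps=\rho+h\,\cI(J\eps)
\end{equation}
has a unique solution $\eps$, a series in $h$ with coefficients in
$\cM\otimes\RR^d$. A \emph{scheme} with $n$ products consists of distinct real
points $t_1,\dots,t_n$ and vectors $Z_1,\dots,Z_n$, where each $Z_i$ is a
fixed linear combination of the coefficients of $\rho$ and of the products
$hJ(t_j)Z_j$ with $j<i$.

\begin{definition}
A scheme \emph{resolves} the functional $\lambda\in\cM^*$ \emph{to order $k$}
if there are real weights $w_i$ such that, for all $J$ and $\rho$,
$$
\lambda(t^j\eps)=\sum_iw_i\,t_i^jZ_i+O(h^{k-j}),\qquad0\le j<k .
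$$
\end{definition}

Since $J$ is graded this implies
\begin{equation}
\label{eq:resolved}
\lambda(J\eps)=\sum_iw_iJ(t_i)Z_i+O(h^k).
\end{equation}
The functionals resolved to order $k$ form a linear space. It is all of
$\cM^*$ for $k=0$, it decreases with $k$, and it can only grow when the scheme
is extended. We write composition by juxtaposition. For example
$\lambda t^i\cI$ is the functional $g\mapsto\lambda(t^i\cI g)$.

\begin{lemma}
\label{lemma:product}
Let $x\in\RR$ differ from all the points of a scheme. If the functionals
$\lambda\circ(t-x)$ and $\lambda\cI$ are resolved to order $k$, then after one
more product, at the point $x$, $\lambda$ is resolved to order $k+1$.
\end{lemma}

\begin{proof}
Let $w_i$ and $w_i'$ be the weights of $\lambda\circ(t-x)$ and of
$\lambda\cI$. Put $v_i=w_i/(t_i-x)$ and
$$
Z=\lambda(\rho)+\sum_iw_i'\,hJ(t_i)Z_i-\sum_iv_iZ_i .
$$
By~\eqref{eq:linear} and~\eqref{eq:resolved} we have
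$\lambda(\eps)=Z+\sum_iv_iZ_i+O(h^{k+1})$. For $1\le j\le k$ write
$t^j=x^j+(t-x)g(t)$ with $\deg g=j-1$. Then
$$
\lambda(t^j\eps)=x^j\lambda(\eps)+\sum_iw_ig(t_i)Z_i+O(h^{k+1-j})
=x^jZ+\sum_iv_it_i^jZ_i+O(h^{k+1-j}),
$$
because $w_ig(t_i)=v_i(t_i^j-x^j)$.
\end{proof}

\begin{corollary}
\label{cor:block}
Suppose that all of $\cM^*$ is resolved to order $k$. Let $\psi\in\cM^*$, let
$n,L\ge1$ and put $k_i=k+\min\{n-i,L\}$. If $\psi t^i\cI$ is resolved to order
$k_i-1$ for $0\le i<n$, then after $n$ more products $\psi t^i$ is resolved to
order $k_i$ for $0\le i<n$.
\end{corollary}

\begin{proof}
Choose distinct new points $t'_0,\dots,t'_{n-1}$ and let
$\psi_i=\psi\circ\prod_{j<i}(t-t'_j)$. The functional $\psi_n$ is resolved to
order $k_n=k$. Suppose that $\psi_{i+1}=\psi_i\circ(t-t_i')$ is resolved to
order $k_{i+1}\ge k_i-1$. The functional $\psi_i\cI$ is a combination of the
$\psi t^j\cI$ with $j\le i$, so it is resolved to order $k_i-1$. By
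Lemma~\ref{lemma:product}, one more product resolves $\psi_i$ to order $k_i$.
We do this for $i=n-1,\dots,0$ and note that $\psi t^i$ is a combination of
$\psi_0,\dots,\psi_i$.
\end{proof}

We say that $\cI$ has a \emph{cycle of gain $L$ and cost $S$} if, for every
$k$, any scheme which resolves $\cM^*$ to order $k$ can be extended by at most
$S$ products so as to resolve $\cM^*$ to order $k+L$. Newton's method carries
a cycle over to the nonlinear equation.

\begin{proposition}
\label{prop:newton}
Suppose that $\eta$ is available and that the remainder $u$ of $y$ satisfies
\begin{equation}
\label{eq:fixed}
u=u_*+h\,\cI f(u)
\end{equation}
with an available polynomial $u_*$. If $\cI$ has a cycle of gain
$L\le p^{2/3}$ and cost $S\ge L$, then $u$ can be computed up to $O(h^{p+1})$
with $\lesssim pS/L$ evaluations.
\end{proposition}

\begin{proof}
Suppose that a graded polynomial $v=u+O(h^k)$ of degree less than $\deg\omega$
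is available. For $k=1$ we take $v=\eta$. With $2k$ evaluations we obtain
$$
\rho=u_*-v+h\,\cI f(v)+O(h^{2k}),
$$
and $\rho=O(h^k)$ by~\eqref{eq:fixed}. The series $J=f'(v)$ is graded, and
$f(u)=f(v)+J(u-v)+O(h^{2k})$. Hence $u-v=\eps+O(h^{2k})$, where $\eps$
solves~\eqref{eq:linear}.

A scheme with at most $\lceil k/L\rceil S$ products resolves $\cM^*$ to order
$k$. It is linear in $\rho$, so all its vectors $Z_i$ are $O(h^k)$ and it
gives $\eps$ up to $O(h^{2k})$. We replace each product $hJ(t_i)Z_i$ by
$$
hf\big(v(t_i)+Z_i\big)-hf\big(v(t_i)\big).
$$
By induction on $i$ this changes every $Z_i$ only by $O(h^{2k})$. So $u$ is
available up to $O(h^{2k})$ after at most $2k+2\lceil k/L\rceil S$
evaluations, and the approximation can again be made graded.

We repeat this for all the powers of two $k\le p$. The total cost is at most
$4p+4pS/L+2S(1+\log_2p)$, which is $\lesssim pS/L$ under our assumptions.
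\end{proof}

\subsection{Derivatives at one point}

\begin{proposition}
\label{prop:one-point}
Let $q$ be an integer with $1\le q^2\le p$. From the input $\eta$ alone, the
remainder of $y$ modulo $t^{q^2}$ can be computed up to $O(h^{p+1})$ with
$\lesssim pq$ evaluations.
\end{proposition}

\begin{proof}
Let $\omega=t^{q^2}$ and $\cI g=\int_0^tg$. Then~\eqref{eq:fixed} holds with
$u_*=\eta$. By Prop.~\ref{prop:newton} it suffices to find a cycle of gain $q$
and cost $6q^2$. Lemma~\ref{lemma:span} in App.~\ref{app:span} provides a
functional $\varphi$ such that the $\varphi\cI^jt^i$ with $i+j\le2q$ span
$\cM^*$.

Suppose that $\cM^*$ is resolved to order $k$. By downward induction on $j$ we
resolve $\varphi\cI^jt^i$ to order $k+3q-i-j$ whenever $i+j\le3q$. Nothing
needs to be done for $i+j=3q$. Integration by parts gives
$t\cI=\cI t+\cI^2$. Hence $\varphi\cI^jt^i\cI$ is a combination of functionals
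$\varphi\cI^{j'}t^{i'}$ with $j'>j$ and $i'+j'=i+j+1$. For $i+j<3q$ these are
already resolved to order $k+3q-i-j-1$. So Cor.~\ref{cor:block} applies with
$\psi=\varphi\cI^j$ and $n=L=3q-j$, and it completes the induction step. In
the end $\cM^*$ is resolved to order $k+q$, at a cost of $3q(3q+1)/2\le6q^2$
products.
\end{proof}

\subsection{Checkpoints}

Now let $\omega$ have degree $m$ and $\nu$ distinct roots, and let $R\ge\nu$
be an integer. The \emph{checkpoints} of $y$ are the values $u(1),\dots,u(R)$
and the coefficients of $t^{m-1},\dots,t^{m-3R}$ in $u$, negative powers being
omitted. These are at most $4R$ linear functionals of $y$. They may be far
fewer than $m$, but together with the differential equation they allow us to
rebuild $u$ quickly.

\begin{proposition}
\label{prop:checkpoints}
Let $\nu\le R\le p^{2/3}$. From $\eta$ and the checkpoints, $u$ can be
computed up to $O(h^{p+1})$ with $\lesssim p\,(1+m/R)$ evaluations.
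\end{proposition}

\begin{proof}
Let $\cT_l\subset\cM^*$ be the span of the coefficients of
$t^{m-1},\dots,t^{m-l}$. Let $\cH_j$ be the span of the functionals
$g\mapsto g^{(i)}(b)$ with $0\le i<j$ and $b=1,\dots,R$, so that $\cH_0=0$. By
Hermite interpolation $\cH_j=\cM^*$ when $jR\ge m$. The checkpoints span
$\cS=\cH_1+\cT_{3R}$.

We first construct $\cI$. Let $F$ be the remainder of $hf(u)$ modulo $\omega$
and let $\omega_1=\prod_a(t-x_a)^{\mu_a-1}$. Both $\dot u$ and $F$ are
congruent to $\dot y$ modulo $\omega_1$. Thus $\dot u-F$ is a multiple of
$\omega_1$ of degree less than $m$. Since $\deg\omega_1=m-\nu$, the
functionals in $\cT_\nu$ restrict to all the functionals on the space of such
multiples. Any $\lambda\in\cH_j$ can be written as
$\lambda(g)=\lambda_0(g)+\lambda_1(\dot g)$ with $\lambda_0\in\cH_1$ and
$\lambda_1\in\cH_{j-1}$. If $\theta\in\cT_\nu$ agrees with $\lambda_1$ on the
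multiples of $\omega_1$, then
\begin{equation}
\label{eq:check}
\lambda(u)=\lambda_0(u)+\theta(\dot u)+(\lambda_1-\theta)(F).
\end{equation}
The first two terms on the right are combinations of checkpoints. Take a basis
of $\cS$ and extend it successively, by elements of $\cH_j$, to bases of
$\cS+\cH_j$ for $j=2,3,\dots$. Define $\lambda\cI=0$ for $\lambda\in\cS$ and
$\lambda\cI=\lambda_1-\theta$ for each added element $\lambda$.
By~\eqref{eq:check}, eq.~\eqref{eq:fixed} holds with an available $u_*$, and
\begin{equation}
\label{eq:lower}
\cS\,\cI=0,\qquad(\cS+\cH_j)\,\cI\subset\cH_{j-1}+\cT_\nu,\quad j\ge1 .
\end{equation}

By Prop.~\ref{prop:newton} it remains to find a cycle of gain $R$ and cost
$2m+5R$. Suppose that $\cM^*$ is resolved to order $k$. If $\psi$ is the
coefficient of $t^{m-1}$, then the $\psi t^i$ with $i<l$ span $\cT_l$. In
particular $\psi t^i\cI=0$ for $i<3R$. So Cor.~\ref{cor:block} with $n=3R$ and
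$L=R$ resolves $\cT_{2R}$ to order $k+R$.

Suppose next that $\cH_{j-1}+\cT_{2R}$ is resolved to order $k+R$, and take
$\psi(g)=\sum_{b=1}^Rg^{(j-1)}(b)$. The quotient in the division of $t^ig$ by
$\omega$ depends only on the coefficients of $t^{m-1},\dots,t^{m-i}$ in $g$.
By Leibniz's rule we therefore have, for $i<2R$,
$$
(\psi t^i)(g)=\sum_{b=1}^Rb^i\,g^{(j-1)}(b)+\lambda_i'(g)
\qquad\text{with }\lambda_i'\in\cH_{j-1}+\cT_{2R}.
$$
Thus $\psi t^i\in\cS+\cH_j$, and by~\eqref{eq:lower} the functional
$\psi t^i\cI$ is resolved to order $k+R$. Cor.~\ref{cor:block} with $n=2R$ and
$L=R$ then resolves $\psi t^i$ to order $k+R$ for $i<R$. The Vandermonde
matrix $(b^i)$ is invertible, so $\cH_j$ is resolved to order $k+R$. After
$\lceil m/R\rceil$ such steps all of $\cM^*$ is, and we have used
$3R+2R\lceil m/R\rceil\le2m+5R$ products.
\end{proof}

\section{Methods of high order}
\label{sec:methods}

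We advance the solution by a multiderivative formula of Adams type, and we
store it by means of partial sums, as can be done for any multistep formula
(see e.g.~\cite{Skeel}). Let $N,\mu\ge1$, $p=N\mu$ and $x\in\RR$. By Hermite
interpolation of $\dot g$ at $x,x-1,\dots,x-N+1$ there are functionals
$\beta_0,\dots,\beta_{N-1}$, each a combination of the derivatives of orders
$1,\dots,\mu$ at $x$, such that
$$
g(1)-g(0)=\sum_{j=0}^{N-1}\beta_j\big(g(\cdot-j)\big)
\qquad\text{when }\deg g\le p .
$$
Define $\alpha_0(g)=g(0)$ and
$\alpha_a(g)=\sum_{j=a}^{N-1}\beta_j(g(\cdot+a-1-j))$ for $1\le a\le N$, so
that $\alpha_N=0$. Since $y$ is graded,
\begin{equation}
\label{eq:adams}
\begin{split}
\alpha_0\big(y(\cdot+1)\big)&=\alpha_0(y)+\alpha_1(y)+\beta_0(y)+O(h^{p+1}),\\
\alpha_a\big(y(\cdot+1)\big)&=\alpha_{a+1}(y)+\beta_a(y),\qquad1\le a<N .
\end{split}
\end{equation}
We call $\alpha_0(y),\dots,\alpha_{N-1}(y)$ the \emph{Adams values}. If the
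$\beta_a(y)$ are computed as combinations of evaluations alone, the Adams
values contribute to $V$ a triangular block with diagonal $(1,0,\dots,0)$.

\begin{theorem}
\label{th:methods}
There is an absolute constant $c_0\ge1$ such that, for all positive integers
$N,\nu,q$, there are explicit zero-stable methods with the following
parameters:
$$
\begin{array}{c|c|c|c}
&\text{order}&\text{values at most}&\text{stages at most}\\
\hline
\mathrm{(a)}&Nq&N&Nq^2\\
\mathrm{(b)}&Nq^2&N&c_0Nq^3\\
\mathrm{(c)}&\nu^3q&6\nu^2&c_0\nu^3q^2
\end{array}
$$
Method \textup{(a)}, and method \textup{(b)} for $N=1$, are multistep
Runge--Kutta methods.
\end{theorem}

\begin{proof}
In each case $p$ denotes the order in the table. The matrix $V$ will have the
simple eigenvalue $1$ and no other nonzero eigenvalue, which implies
zero-stability.

(a) We store $y(0),y(-1),\dots,y(1-N)$ and perform $q$ Picard sweeps
(Lemma~\ref{lemma:sweep}), at a cost of $pq$ evaluations. The last sweep gives
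the derivatives of orders $1,\dots,q$ at these $N$ points. They determine
$\dot y$ up to $O(h^{p+1})$, and we put $y(1)=y(0)+\int_0^1\dot y$. The other
values are shifted.

(b) We store the Adams values for $x=0$ and $\mu=q^2$.
Prop.~\ref{prop:one-point}, followed by one sweep, gives
$y^{(1)}(0),\dots,y^{(\mu)}(0)$ up to $O(h^{p+1})$ with $\lesssim pq$
evaluations. Then we apply~\eqref{eq:adams}.

(c) Put
$$
N=R=\nu^2,\qquad\mu=\nu q,\qquad x=-\nu,\qquad
\omega=\prod_{a=1}^\nu(t+a)^{aq}.
$$
Then $p=N\mu$, $\nu\le R\le p^{2/3}$ and $\deg\omega\le qR$. We store the $N$
Adams values, the past values $y(-a)$ for $1\le a<\nu$, and the checkpoints of
$y$ relative to $\omega$. These are at most $6\nu^2$ vectors.

A step begins by rebuilding $y$ modulo $\omega$, which takes $\lesssim pq$
evaluations by Prop.~\ref{prop:checkpoints}. Since $y(0)$ is stored, we then
have $y$ modulo $t\omega$. We perform $q$ sweeps, at a further cost of $pq$.
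Up to $O(h^{p+1})$, the last sweep gives
\begin{equation}
\label{eq:jets}
y^{(j)}(-a),\qquad0\le a\le\nu,\quad1\le j<(a+1)q,
\end{equation}
as combinations of evaluations alone. The derivatives at $-\nu$ include those
of orders $1,\dots,\mu$, so we can update the Adams values
by~\eqref{eq:adams}. The past values are shifted. The checkpoints of
$y(\cdot+1)$ are linear combinations of the $y^{(j)}(-a)$ with $0\le a<\nu$
and $0\le j<(a+1)q$. We compute them from~\eqref{eq:jets} and from the stored
values $y(0),\dots,y(1-\nu)$.

The old checkpoints enter the output only through the evaluations. So $V$ is
block triangular, and its diagonal blocks are the Adams block, a nilpotent
shift and zero.
\end{proof}

\begin{remark}
In method \textup{(c)} a grid point receives $q$ new derivatives in each of
$\nu$ consecutive steps before it enters the Adams formula, and one sweep
serves all these points at once. This is the mechanism measured by
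eq.~\eqref{eq:upgrade} in the proof of the barrier. All three methods store
$y(0)$ itself, so no finishing procedure is needed.
\end{remark}

\section{The maximal order}
\label{sec:main}

\begin{theorem}
\label{th:main}
Uniformly in $r,s\ge1$,
$$
P(r,s)\asymp r+\min\big\{s,\ r^{3/4}s^{1/2}+r^{1/3}s^{2/3}\big\},
\qquad
\Pms(r,s)\asymp r+(rs)^{1/2}+s^{2/3}.
$$
The upper bounds hold for all triangular methods of the respective class,
whether zero-stable or not.
\end{theorem}

\begin{proof}
Consider a triangular method of order $p\ge2$. If $s\le p$ then $\delta\le6$,
and Thm.~\ref{th:barrier} gives $p\lesssim r^{3/2}$. Together with
Prop.~\ref{prop:linear} this yields
$$
p\lesssim r+\min\{s,r^{3/2}\}\le r+\min\{s,r^{3/4}s^{1/2}\}.
$$
If $s>p$ then $\delta\le7s/p$, and Thm.~\ref{th:barrier} gives
$p\lesssim rs^2/p^2+r^{3/2}s/p$. Hence
$p\lesssim r^{1/3}s^{2/3}+r^{3/4}s^{1/2}$, while also $p<s$. For a multistep
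Runge--Kutta method, Thm.~\ref{th:barrier-ms} gives $p\lesssim r$ in the first
case. In the second it gives $p\lesssim rs/p+s^2/p^2$, that is
$p\lesssim(rs)^{1/2}+s^{2/3}$.

For the lower bounds, Ex.~\ref{ex:adams} provides the term $r$, and this
suffices when $s\le c_0r$. Let $s>c_0r$. Method (a) of Thm.~\ref{th:methods}
with $N=r$ and $q=\lfloor(s/r)^{1/2}\rfloor$ has order $\gtrsim(rs)^{1/2}$.
Method (b) with $N=1$ and $q=\lfloor(s/c_0)^{1/3}\rfloor$ has order
$\gtrsim s^{2/3}$. This proves the statement about $\Pms$.

Method (b) with $N=r$ and $q=\lfloor(s/(c_0r))^{1/3}\rfloor$ gives
$P(r,s)\gtrsim r^{1/3}s^{2/3}$, which is all that is needed for $r<6$. For
$r\ge6$ we also use method (c) with
$$
\nu=\big\lfloor\min\{(r/6)^{1/2},(s/c_0)^{1/3}\}\big\rfloor,\qquad
q=\big\lfloor(s/(c_0\nu^3))^{1/2}\big\rfloor .
$$
Both integers are positive, the method has at most $r$ values and $s$ stages,
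and its order is
$\nu^3q\gtrsim\nu^{3/2}s^{1/2}\gtrsim\min\{s,r^{3/4}s^{1/2}\}$.
\end{proof}

\begin{corollary}
The ratio $P(r,s)/\Pms(r,s)$ tends to infinity when both $r$ and $s/r$ do. To
reach order $p$ with $O(p)$ stages, an explicit zero-stable method needs at
least a constant times $p^{2/3}$ values, and $O(p^{2/3})$ values suffice. An
explicit multistep Runge--Kutta method needs at least a constant times $p$
values.
\end{corollary}

\begin{proof}
The first statement follows by comparing the two formulas of
Thm.~\ref{th:main}. If $s=O(p)$ then $\delta=O(1)$, and the lower bounds on
$r$ are Thms.~\ref{th:barrier} and~\ref{th:barrier-ms}. For sufficiency take
method (c) with $q=1$ and $\nu=\lceil p^{1/3}\rceil$.
\end{proof}

\begin{remark}
\label{rem:limits}
Order can also be defined relative to a starting procedure given by arbitrary
B-series~\cite{HW,B06}. This wider notion includes effective order, and
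two-step Runge--Kutta methods which reuse stages of low stage order. Our
constructions remain valid for it, but our upper bounds are not proved for it,
because Lemma~\ref{lemma:weights} uses that the inputs are linear functionals
of the solution. We do not know whether Thm.~\ref{th:main} persists in that
setting. We have also made no attempt to find the best constants or to control
the size of the coefficients, so the methods of Sect.~\ref{sec:methods} are
not proposed for practical computation.
\end{remark}

\appendix
\section{A spanning lemma}
\label{app:span}

\begin{lemma}
\label{lemma:span}
Let $\cM=\RR[t]/(t^{q^2})$ and $\cI g=\int_0^tg$. There is $\varphi\in\cM^*$
such that the functionals $\varphi\cI^jt^i$ with $i+j\le2q$ span $\cM^*$.
\end{lemma}

\begin{proof}
Let $\gamma_n$ be the coefficient of $t^n$. Put $n_a=aq-1$ and
$\varphi=\sum_{a=1}^q\gamma_{n_a}$. For $0\le j\le l$ we have
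$$
\varphi\cI^jt^{l-j}
=\sum_{a:\,n_a\ge l}\frac{(n_a-j)!}{n_a!}\,\gamma_{n_a-l}
=\sum_{a:\,n_a\ge l}g_j(n_a)\,\frac{(n_a-l)!}{n_a!}\,\gamma_{n_a-l},
$$
where $g_j(n)=\prod_{j\le i<l}(n-i)$ has degree $l-j$. The polynomials
$g_0,\dots,g_l$ span those of degree at most $l$, and the sum has at most $q$
terms. So for $l\ge q-1$ we can isolate each $\gamma_{n_a-l}$ by Lagrange
interpolation. As $l$ runs from $q-1$ to $2q-2$ this gives all the $\gamma_n$
with $0\le n\le q^2-q$. For $0\le l\le q-2$ the functional $\varphi t^l$
differs from $\gamma_{q^2-1-l}$ by a combination of those, and this gives the
remaining coefficients.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Albrecht} P.~Albrecht, A new theoretical approach to Runge--Kutta
methods, \emph{SIAM J. Numer. Anal.} 24 (1987), 391--406.

\bibitem{BBMRZ} A.~Baeza, S.~Boscarino, P.~Mulet, G.~Russo and D.~Zor\'{\i}o,
Approximate Taylor methods for ODEs, \emph{Comput. \& Fluids} 159 (2017),
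156--166.

\bibitem{BKSS} A.~Biswas, D.~Ketcheson, B.~Seibold and D.~Shirokoff, Algebraic
structure of the weak stage order conditions for Runge--Kutta methods,
arXiv:2204.03603.

\bibitem{BK} R.~P. Brent and H.~T. Kung, Fast algorithms for manipulating
formal power series, \emph{J. ACM} 25 (1978), 581--595.

\bibitem{Burrage} K.~Burrage, Order properties of implicit multivalue methods
for ordinary differential equations, \emph{IMA J. Numer. Anal.} 8 (1988),
43--69.

\bibitem{B65} J.~C. Butcher, On the attainable order of Runge--Kutta methods,
\emph{Math. Comp.} 19 (1965), 408--417.

\bibitem{B66} J.~C. Butcher, On the convergence of numerical solutions to
ordinary differential equations, \emph{Math. Comp.} 20 (1966), 1--10.

\bibitem{B72} J.~C. Butcher, An algebraic theory of integration methods,
\emph{Math. Comp.} 26 (1972), 79--106.

\bibitem{B75} J.~C. Butcher, An order bound for Runge--Kutta methods,
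\emph{SIAM J. Numer. Anal.} 12 (1975), 304--315.

\bibitem{B85} J.~C. Butcher, The non-existence of ten stage eighth order
explicit Runge--Kutta methods, \emph{BIT} 25 (1985), 521--540.

\bibitem{B93} J.~C. Butcher, Diagonally-implicit multi-stage integration
methods, \emph{Appl. Numer. Math.} 11 (1993), 347--363.

\bibitem{B06} J.~C. Butcher, General linear methods, \emph{Acta Numer.} 15
(2006), 157--256.

\bibitem{CMO} A.~J. Christlieb, C.~B. Macdonald and B.~W. Ong, Parallel
high-order integrators, \emph{SIAM J. Sci. Comput.} 32 (2010), 818--835.

\bibitem{CV} G.~J. Cooper and J.~H. Verner, Some explicit Runge--Kutta methods
of high order, \emph{SIAM J. Numer. Anal.} 9 (1972), 389--405.

\bibitem{Dahlquist} G.~Dahlquist, Convergence and stability in the numerical
integration of ordinary differential equations, \emph{Math. Scand.} 4 (1956),
33--53.

\bibitem{Gragg} W.~B. Gragg, On extrapolation algorithms for ordinary initial
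value problems, \emph{SIAM J. Numer. Anal.} 2 (1965), 384--403.

\bibitem{GS} W.~B. Gragg and H.~J. Stetter, Generalized multistep
predictor-corrector methods, \emph{J. ACM} 11 (1964), 188--209.

\bibitem{Gubinelli} M.~Gubinelli, Ramification of rough paths,
\emph{J. Differential Equations} 248 (2010), 693--721.

\bibitem{HNW} E.~Hairer, S.~P. N\o rsett and G.~Wanner, \emph{Solving Ordinary
Differential Equations I}, 2nd ed., Springer, 1993.

\bibitem{HW} E.~Hairer and G.~Wanner, On the Butcher group and general
multi-value methods, \emph{Computing} 13 (1974), 1--15.

\bibitem{HH} J.~He and J.~Huang, Low stage and high order explicit
Runge--Kutta methods via $Q$- and $D$-conditions: several construction
details, arXiv:2605.16995.

\bibitem{Jackiewicz} Z.~Jackiewicz, \emph{General Linear Methods for Ordinary
Differential Equations}, Wiley, 2009.

\bibitem{JN} R.~Jeltsch and O.~Nevanlinna, Dahlquist's first barrier for
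multistage multistep formulas, \emph{BIT} 24 (1984), 538--555.

\bibitem{Skeel} R.~D. Skeel, Equivalent forms of multistep formulas,
\emph{Math. Comp.} 33 (1979), 1229--1250.

\end{thebibliography}

\end{document}
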